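\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Approximation by $\lambda$-expansions]{Khintchine and Jarn\'ik theorems for $\lambda$-expansions beyond transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the approximation of real numbers by the $2^n$ sums $\sum_{k<n}\omega_k\lambda^k$, $\omega_k\in\{0,1\}$. We prove that Khintchine's theorem holds for almost every $\lambda$ in the whole interval $(1/2,1)$: for every $\psi$ such that $2^n\psi(n)$ is non-increasing, the $\psi$-approximable points have zero or full measure according as $\sum 2^n\psi(n)$ converges or diverges. This is Baker's conjecture on approximation regular bases, under Khintchine's monotonicity assumption. Monotonicity can be dropped, either by losing a factor $n^3$ in the series or by letting the null set of parameters depend on $\psi$. Earlier results of this type required transversality, that is $\lambda<0.668$. We also obtain a Jarn\'ik theorem, and we allow any finite set of digits. The main step is the equidistribution of finite Bernoulli convolutions at the scale $2^{-n}$.
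\end{abstract}

\maketitle

\section{Introduction}

A basic problem of metric Diophantine approximation is to measure the set of points which lie in infinitely many balls of a given family. For balls centred at the rationals, the Lebesgue measure of this set is given by Khintchine's theorem and its Hausdorff measures by Jarn\'ik's. The mass transference principle of Beresnevich and Velani \cite{BV} deduces the second theorem from the first. The problem has since been studied for centres which are random \cite{JJMS} or which form an orbit \cite{FST,Dav}; see \cite{HHL} for a survey of related dynamical questions.

A family of centres which is much less understood comes from expansions in a non-integer base. For $1/2<\lambda<1$ and $\psi:\N\to[0,+\infty)$ tending to $0$, consider
\[
W_\lambda(\psi)=\Big\{y:\ \Big|y-\sum_{k=0}^{n-1}\omega_k\lambda^k\Big|\le\psi(n)\ \text{for some }\omega\in\{0,1\}^n,\ \text{i.o.}\Big\}\subset\Big[0,\frac1{1-\lambda}\Big],
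\]
where i.o.\ stands for infinitely many $n$. This set is null when $\sum 2^n\psi(n)<+\infty$. The converse requires the $2^n$ sums of level $n$ to be about $2^{-n}$ apart, and it fails when distinct words give the same sum.

Persson and Reeve considered $\psi(n)=2^{-\alpha n}$ with $\alpha>1$. They obtained $\dim_H W_\lambda(\psi)=1/\alpha$ for almost every $\lambda\in(1/2,2/3)$ in \cite{PR1}, and for almost every $\lambda\in(1/2,1)$ in \cite{PR2}. The finer question of the Lebesgue measure was raised by Baker \cite{Bak1}, for one-sided approximation. He called $\beta=1/\lambda$ \emph{approximation regular} if
\begin{equation}\label{eq:baker}
\sum_{n\ge1}2^n\psi(n)=+\infty\ \Longrightarrow\ \text{almost every point is $\psi$-approximable}.
\end{equation}
He proved that Garsia numbers have this property, and conjectured that almost every $\beta\in(1,2)$ has it. In \cite{Bak2} he obtained full measure for $\psi(n)=u_n2^{-n}$, where $u_n\to+\infty$ is given, and almost every $\beta\in(1.497\ldots,2)$. His memoir \cite{Bak3} treats a larger class of functions $\psi$ in the same range of bases.

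This range, $\lambda<0.668$, is the one in which power series with coefficients in $\{-1,0,1\}$ are known to have no double zero, and such zeros do occur just beyond it \cite{SS}. The same restriction appears in the upper bound of Benjamini and Solomyak \cite{BS} for the pair correlations of the sums. For the infinite sums there are ways around it: Solomyak \cite{Sol} discards a proportion of the digits, and the methods of Hochman \cite{Hoc} and Shmerkin \cite{Shm1,Shm2} need no transversality. They do not reach \eqref{eq:baker}, in which every digit counts and the scale $2^{-n}$ is exponentially smaller than $\lambda^n$.

In this article we remove the restriction. We prove that, for almost every $\lambda\in(1/2,1)$, the implication \eqref{eq:baker} holds simultaneously for all $\psi$ such that $2^n\psi(n)$ is non-increasing. To our knowledge this is new even for $\lambda<0.668$. We also prove that \eqref{eq:baker} holds for any given $\psi$ and almost every $\lambda\in(1/2,1)$. Finally, for almost every $\lambda$ and all $\psi$,
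\[
\dim_H W_\lambda(\psi)=\min\{1,s_\psi\},\qquad s_\psi=\inf\Big\{s>0:\sum_{n\ge1}2^n\psi(n)^s<+\infty\Big\}.
\]
Baker's conjecture as he stated it asks for a single null set valid for all $\psi$, however irregular. In that form we prove it only up to a factor $n^3$ in the series; see Section \ref{sec:persp}.

Our strategy has parallels in the work of Daviaud \cite{Dav} on orbits of mixing systems. Rather than control all the centres, he keeps those at which a regularity estimate holds. For these he proves a full measure statement by a second moment computation and Fubini's theorem, and he concludes by mass transference. Here there is no mixing, and the average is taken over $\lambda$. Each centre becomes a curve in the $(\lambda,y)$-plane, and the centres to be discarded are those whose curve is nearly tangent to another one. Most of the work is to show that there are few of them.

For this we use Zahl's Kakeya inequality for curves \cite{Zahl}, which extends a theorem of Wolff \cite{Wol} and is closely related to the projection theorem of \cite{GGW}. It loses a factor $2^{\eps n}$, which \eqref{eq:baker} cannot afford. We recover this loss from a gain at large scales, obtained by induction on the number of derivatives. Several other ingredients are classical. Submultiplicativity of correlation sums goes back to \cite{PSol}, and the splitting according to the size of a derivative is used as in \cite{BKM}. The cancellation in Section \ref{s:equi} is in the spirit of \cite{PSch}. Bounding a good part in $L^2$ and a bad part in $L^1$ is as in \cite{GIOW}, and the passage from separated centres to full measure follows Baker's arguments.

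\section{Preliminaries}

We start with some notation. Throughout, $D\subset\R$ is a finite set of $b\ge2$ digits with $0\in D$, and $\delta_n=b^{-n}$. For $\lambda\in(1/b,1)$ and a finite or infinite word $\omega$ on $D$, write
\[
F_\omega(\lambda)=\sum_{k\ge0}\omega_k\lambda^k,\qquad A_n(\lambda)=\{F_\omega(\lambda):\omega\in D^n\},\qquad K_\lambda=\{F_\omega(\lambda):\omega\in D^{\N}\}.
\]
Note that $A_n(\lambda)\subset K_\lambda$. The laws of $F_\omega(\lambda)$, for $\omega$ uniform in $D^n$ and in $D^\N$, are denoted $\nu_{\lambda,n}$ and $\nu_\lambda=\nu_{\lambda,\infty}$.

An \emph{approximation function} is a map $\psi:\N\to[0,+\infty)$ tending to $0$. We set
\[
W_\lambda(\psi)=\limsup_{n\to+\infty}\big(A_n(\lambda)+[-\psi(n),\psi(n)]\big),\qquad
W^+_\lambda(\psi)=\limsup_{n\to+\infty}\big(A_n(\lambda)+[0,\psi(n)]\big),
\]
so that $W^+_\lambda(\psi)\subset W_\lambda(\psi)\subset K_\lambda$.

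The Lebesgue measure is denoted $\LL$. For an interval $J$, $|J|$ is its length and $LJ$ is the interval with the same centre and length $L|J|$. We put $\varphi_t=\frac1{2t}\mathbf 1_{[-t,t]}$. The notation $X\lesssim Y$ means $X\le CY$. The constant $C$ may depend on $D$, on the intervals of parameters and on the exponents which have been fixed, but never on $n$, on the scales or on the words.

\subsection{Recall on limsup sets}

We use the Chung--Erd\H os inequality,
\[
\LL\Big(\bigcup_iE_i\Big)\ge\frac{\big(\sum_i\LL(E_i)\big)^2}{\sum_{i,j}\LL(E_i\cap E_j)}.
\]
By a \emph{dimension function} we mean a continuous non-decreasing $f$ with $f(0)=0$, such that $f(r)/r$ is non-increasing and tends to $+\infty$ as $r\to0$. The associated Hausdorff measure is denoted $\mathcal H^f$.

\begin{theorem}[{\cite[Theorem 3]{BV}}]\label{thm:mtp}
Let $K\subset\R$ be a non-empty compact set with $\LL(K\cap B(y,r))\ge cr$ for some $c>0$, all $y\in K$ and all $r\le1$. Let $f$ be a dimension function, $y_i\in K$, and $r_i>0$ with $r_i\to0$. If $\limsup_iB(y_i,f(r_i))$ has full Lebesgue measure in $K$, then $\mathcal H^f(\limsup_iB(y_i,r_i))=+\infty$.
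\end{theorem}

\subsection{A Kakeya inequality for polynomials}

For a polynomial $p$, put $p^\Delta=\{(u,v)\in[0,1]\times\R:|v-p(u)|\le\Delta\}$. Zahl's theorem applies to uniformly smooth families of functions which forbid tangency of order $k$. A bounded set of polynomials of degree at most $k$ is such a family, and this is the only case we need.

\begin{theorem}[{\cite[Theorem 1.7]{Zahl}}]\label{thm:zahl}
Let $k\ge1$, $A\ge1$ and $\eps>0$. There is $C>0$ with the following property. Let $0<\Delta\le1$ and let $\cP$ be a set of real polynomials of degree at most $k$ and of norm at most $A$ in $C^k([0,1])$. Assume that every ball of $C^k([0,1])$ of radius $r\ge\Delta$ contains at most $r/\Delta$ elements of $\cP$. Then
\[
\Big\|\sum_{p\in\cP}\mathbf 1_{p^\Delta}\Big\|_{L^{(k+1)/k}(\R^2)}\le C\Delta^{-\eps}.
\]
\end{theorem}

\subsection{Random power series}

Fix a compact interval $\Lambda=[\lambda_-,\lambda_+]\subset(1/b,1)$ and set
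\[
s=\frac{\log b}{\log(1/\lambda_-)}>1.
\]
For each order, the derivatives of power series with coefficients in $D$ or $D-D$ are uniformly bounded on $\Lambda$. Let $\omega,\omega'$ be independent and uniform in $D^\N$. We write
\[
P=F_\omega-F_{\omega'},
\]
and $P_n$ for the sum of the first $n$ terms of $P$. The coefficients of $P$ are independent, and each vanishes with probability $1/b$.

If $R(\lambda)=\lambda^mT(\lambda)$, Leibniz's formula gives, on $\Lambda$ and for $i<j$,
\begin{equation}\label{eq:leib}
|R^{(i)}|\lesssim(1+m)^j\lambda^m\max_{l\le i}|T^{(l)}|,\qquad
|T^{(i)}|\lesssim(1+m)^j\lambda^{-m}\max_{l\le i}|R^{(l)}|.
\end{equation}

\begin{lemma}\label{lem:order}
There is $j_0\ge2$ such that, for $\lambda\in\Lambda$, $r>0$, $n\ge1$ and $s'<s$,
\[
\PP\Big(P_n\not\equiv0,\ \max_{i<j_0}|P_n^{(i)}(\lambda)|\le r\Big)\lesssim(n^{j_0}r)^s,\qquad
\PP\Big(\max_{i<j_0}|P^{(i)}(\lambda)|\le r\Big)\lesssim r^{s'}.
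\]
\end{lemma}

\begin{proof}
The series $T$ with coefficients in $D-D$ and $T(0)\ne0$ form a compact set for local uniform convergence in the unit disc, and none of them vanishes identically. The open sets $\{(T,\lambda):\max_{i<j}|T^{(i)}(\lambda)|>1/j\}$ increase with $j$ and cover the product of this compact set with $\Lambda$. So one of them, of index $j_0$, is the whole product.

By \eqref{eq:leib}, a series $R$ whose first non-zero coefficient has index $m$ therefore satisfies $\max_{i<j_0}|R^{(i)}(\lambda)|\gtrsim(1+m)^{-j_0}\lambda_-^m$. The first $m$ coefficients of $P$ vanish with probability $b^{-m}=\lambda_-^{sm}$. Both estimates follow.
\end{proof}

From now on we fix $j_0$, and the exponent
\begin{equation}\label{eq:a}
a=\Big\lceil\frac{j_0s+2}{s-1}\Big\rceil\ge3.
\end{equation}

\section{Statement of the results}

\subsection{General theorems}

If $\sum b^n\psi(n)<+\infty$, the Borel--Cantelli lemma shows that $W_\lambda(\psi)$ is null for every $\lambda$. Our main result is the converse.

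\begin{theorem}\label{thm:K}
There is a set $\Omega\subset(1/b,1)$ of full Lebesgue measure such that, for $\lambda\in\Omega$, one has $\LL(K_\lambda)>0$ and
\begin{equation}\label{eq:full}
\LL\big(K_\lambda\setminus W^+_\lambda(\psi)\big)=0
\end{equation}
for every approximation function $\psi$ satisfying one of the following conditions:
\begin{itemize}
\item[(1)] $b^n\psi(n)$ is non-increasing and $\sum_n b^n\psi(n)=+\infty$;
\item[(2)] $\sum_n n^{-3}b^n\psi(n)=+\infty$.
\end{itemize}
Moreover, for any approximation function $\psi$ with $\sum_nb^n\psi(n)=+\infty$, \eqref{eq:full} holds for almost every $\lambda\in(1/b,1)$.
\end{theorem}

\begin{theorem}\label{thm:J}
Let $f$ be a dimension function and $\psi$ an approximation function.
\begin{itemize}
\item[(1)] If $\sum_nb^nf(\psi(n))<+\infty$, then $\mathcal H^f(W_\lambda(\psi))=0$ for every $\lambda$.
\item[(2)] If $\sum_nb^nf(\psi(n))=+\infty$, then $\mathcal H^f(W_\lambda(\psi))=+\infty$ for almost every $\lambda\in(1/b,1)$. This holds for every $\lambda\in\Omega$ when $f\circ\psi$ satisfies condition (1) or (2) of Theorem \ref{thm:K}.
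\item[(3)] For every $\lambda\in\Omega$, $\dim_HW_\lambda(\psi)=\min\{1,s_\psi\}$, where $s_\psi$ is the infimum of the $\alpha>0$ such that $\sum_nb^n\psi(n)^\alpha<+\infty$.
\end{itemize}
\end{theorem}

Both theorems follow from an equidistribution result. When $\nu_\lambda$ has a density $f_\lambda$, write
\[
e_n(\lambda,t)=\|\nu_{\lambda,n}*\varphi_t-f_\lambda\|_{L^1(\R)}.
\]

\begin{theorem}\label{thm:E}
For almost every $\lambda\in(1/b,1)$, the measure $\nu_\lambda$ has a density, and:
\begin{itemize}
\item[(1)] $e_n(\lambda,n^3b^{-n})\to0$;
\item[(2)] there is $C(\lambda)<+\infty$ such that, for every $M\in\{1,2,4,\dots\}$,
\[
\limsup_{N\to+\infty}\frac1N\sum_{n=1}^Ne_n(\lambda,Mb^{-n})\le\frac{C(\lambda)}{\sqrt M}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item The scale $b^{-n}$ cannot be improved, since $\nu_{\lambda,n}$ has at most $b^n$ atoms.
\item The existence of $f_\lambda$ for almost every $\lambda$ is due to Solomyak \cite{Sol} for $D=\{0,1\}$ and to Shmerkin \cite{Shm1} in general. We do not use it; it comes out of the proof.
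\end{itemize}
\end{remark}

\subsection{Application to $\beta$-expansions}

For $\beta\in(1,2)$, Baker's set $V_\beta(\psi)$ consists of the points $y\in[0,\frac1{\beta-1}]$ such that, for infinitely many $n$, some $\epsilon\in\{0,1\}^n$ satisfies
\[
0\le y-\sum_{k=1}^n\epsilon_k\beta^{-k}\le\psi(n).
\]
With $D=\{0,1\}$ and $\lambda=1/\beta$, one has $\lambda W^+_\lambda(\psi)\subset V_\beta(\psi)$ and $\lambda K_\lambda=[0,\frac1{\beta-1}]$. Theorem \ref{thm:K} therefore gives the following.

\begin{corollary}
For almost every $\beta\in(1,2)$ and every $\psi$ such that $2^n\psi(n)$ is non-increasing,
\[
\LL(V_\beta(\psi))=\begin{cases}0&\text{if }\sum_n2^n\psi(n)<+\infty,\\ \frac1{\beta-1}&\text{if }\sum_n2^n\psi(n)=+\infty.\end{cases}
\]
For an arbitrary approximation function $\psi$, the same formula holds for almost every $\beta\in(1,2)$.
\end{corollary}

\subsection{Scheme of proof}

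Two words collide at $\lambda$ when their curves $F_\omega$ and $F_{\omega'}$ are close at $\lambda$. The proof has four steps.
\begin{itemize}
\item[(1)] At large scales, colliding curves rarely have close slopes (Section \ref{s:jets}).
\item[(2)] Hence the curves with a given slope form a sparse family. Theorem \ref{thm:zahl} then shows that, once an exponentially small proportion of the words is discarded, no tangential collision remains at the scale $b^{-n}$ (Section \ref{s:tang}).
\item[(3)] For the remaining words, a second moment computation in $\lambda$ proves Theorem \ref{thm:E} (Section \ref{s:equi}).
\item[(4)] The Chung--Erd\H os inequality and mass transference give Theorems \ref{thm:K} and \ref{thm:J} (Section \ref{s:limsup}).
\end{itemize}

\section{Small values of a random series and of its derivative}\label{s:jets}

For $\lambda\in\Lambda$ and $t_0,\dots,t_{j-1}>0$, define
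\[
Q(\lambda;t_0,\dots,t_{j-1})=\PP\big(|P^{(i)}(\lambda)|\le t_i\text{ for all }i<j\big).
\]
We write $Q_j(\lambda;r)$ when all the $t_i$ are equal to $r$, and $Q_0=1$.

\begin{definition}
A compact interval $I$ with $3I\subset\Lambda$ is \emph{admissible} if there is $\eta\in(0,1/2]$ such that
\begin{equation}\label{eq:adm}
Q(\lambda;t,\rho)\lesssim t\rho^\eta\qquad\text{for }\lambda\in3I,\ 0<\rho\le1,\ t\ge\rho^a.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:adm}
Almost every point of $\Lambda$ is interior to an admissible interval.
\end{proposition}

\subsection{Some useful lemmas}

\begin{lemma}\label{lem:doub}
Let $v\in\R^j$ and $M_0,\dots,M_{j-1}\ge1$. Then
\[
\PP\big(|P^{(i)}(\lambda)-v_i|\le M_it_i\text{ for all }i<j\big)\lesssim M_0\cdots M_{j-1}\,Q(\lambda;t_0,\dots,t_{j-1}).
\]
\end{lemma}

\begin{proof}
Tile $\R^j$ by boxes with sides $t_0,\dots,t_{j-1}$, indexed by $z\in\mathbb Z^j$. Let $p_z$ be the probability that $(F_\omega^{(i)}(\lambda))_{i<j}$ lies in the box $z$. Then $\sum_zp_z^2\le Q(\lambda;t_0,\dots,t_{j-1})$. The probability to be estimated is at most a sum of $O(M_0\cdots M_{j-1})$ terms $\sum_zp_zp_{z+w}$, and each of them is at most $\sum_zp_z^2$.
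\end{proof}

\begin{lemma}\label{lem:fact}
For each $j$ there is $C$ such that, for $\lambda\in\Lambda$ and $0<t_0\le\dots\le t_{j-1}\le r\le1$,
\[
Q(\lambda;t_0,\dots,t_{j-1})\le C\log^C(2/r)\;Q_j(\lambda;r)\;Q\Big(\lambda;\frac{t_0}r,\dots,\frac{t_{j-1}}r\Big).
\]
\end{lemma}

\begin{proof}
Let $m\ge0$ be the least integer with $\lambda^m\le r$, and put $\mu=(1+m)^j\lesssim\log^j(2/r)$. Write $P=P_m+\lambda^mT$, where $T$ has the law of $P$ and is independent of $P_m$. By \eqref{eq:leib}, the derivatives of $\lambda^mT$ of order less than $j$ are $O(\mu r)$.

So the event to be estimated is contained in the event $\mathcal E$ that $|P_m^{(i)}(\lambda)|\le C_1\mu r$ for all $i<j$. On $\mathcal E$ the same bounds hold for $P$, with a larger constant. Lemma \ref{lem:doub} then gives $\PP(\mathcal E)\lesssim\mu^jQ_j(\lambda;r)$.

Now condition on $P_m$. Since the $t_i$ are non-decreasing, the second inequality of \eqref{eq:leib} confines each $T^{(i)}(\lambda)$ to an interval of length $O(\mu t_i/r)$ determined by $P_m$. We conclude with Lemma \ref{lem:doub} again.
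\end{proof}

Define
\[
d_j(\lambda)=\limsup_{r\to0}\frac{\log Q_j(\lambda;r)}{\log r}.
\]
Then $0=d_0\le d_1\le d_2\le\cdots$. Moreover $d_j\le j$ by Lemma \ref{lem:doub}, and $d_{j_0}\ge s>1$ by Lemma \ref{lem:order}.

\begin{lemma}\label{lem:unif}
For $\lambda_0\in\Lambda$ and $\eps>0$, one has $Q_j(\lambda;r)\lesssim r^{d_j(\lambda_0)-\eps}$ for all $r\le1$ and all $\lambda$ in a neighbourhood of $\lambda_0$. In particular $d_j$ is lower semicontinuous.
\end{lemma}

\begin{proof}
With $C$ as in Lemma \ref{lem:fact}, choose $r_0<1$ such that $C\log^C(2/r_0)Q_j(\lambda_0;2r_0)\le r_0^{d_j(\lambda_0)-\eps}$. For $\lambda$ close to $\lambda_0$ one has $Q_j(\lambda;r_0)\le Q_j(\lambda_0;2r_0)$. Lemma \ref{lem:fact} then gives $Q_j(\lambda;r_0^{k+1})\le r_0^{d_j(\lambda_0)-\eps}Q_j(\lambda;r_0^k)$ for every $k\ge0$.
\end{proof}

\subsection{Induction on the number of derivatives}

\begin{lemma}\label{lem:ind}
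For every $j\ge1$ and almost every $\lambda\in\Lambda$,
\[
d_j(\lambda)\ge\min\{d_{j+1}(\lambda),\,1+d_{j-1}(\lambda)\}.
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails at an interior point $\lambda_0$. We show that $\lambda_0$ is not a Lebesgue point of $d_j$. Write $d_i$ for $d_i(\lambda_0)$, and set
\[
g=\min\{1,\ d_{j+1}-d_j,\ 1+d_{j-1}-d_j\}>0,\qquad\theta=\frac g4,\qquad\eps=\frac{g^2}{16}.
\]
Let $U$ be an interval around $\lambda_0$ on which Lemma \ref{lem:unif} holds for the indices $j-1$, $j$, $j+1$. For small $r$, we split $\int_UQ_j(\lambda;r)\,d\lambda$ according to the size of $P^{(j)}(\lambda)$.

\emph{Case 1: $|P^{(j)}(\lambda)|\le r^\theta$.} By Lemma \ref{lem:fact}, the probability is at most
\[
Q(\lambda;r,\dots,r,r^\theta)\lesssim\log^C(2/r)\,Q_{j+1}(\lambda;r^\theta)\,Q_j(\lambda;r^{1-\theta})\lesssim r^{d_j+\theta g-2\eps}.
\]

\emph{Case 2: $|P^{(j)}(\lambda)|>r^\theta$.} Cut $U$ into $O(r^{-1/2})$ intervals $J$ of length at most $r^{1/2}$. Suppose that $J$ contains a point at which $|P^{(i)}|\le r$ for all $i<j$ and $|P^{(j)}|>r^\theta$. Since $\theta\le1/4$, one has $|P^{(j)}|\ge r^\theta/2$ on $J$. Hence the set of such points of $J$ has measure at most $4r^{1-\theta}$.

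Moreover, at the left endpoint $z$ of $J$, Taylor's formula gives $|P^{(i)}(z)|\lesssim r$ for $i\le j-2$ and $|P^{(j-1)}(z)|\lesssim r^{1/2}$. By Lemmas \ref{lem:doub} and \ref{lem:fact}, this has probability
\[
\lesssim\log^C(2/r)\,Q_j(z;r^{1/2})\,Q_{j-1}(z;r^{1/2})\lesssim r^{\frac{d_j+d_{j-1}}2-2\eps}.
\]
Summing over $J$, the contribution of this case is
\[
\lesssim r^{\frac{1+d_{j-1}+d_j}2-\theta-2\eps}\le r^{d_j+\frac g4-2\eps}.
\]

Since $g/4\ge\theta g=4\eps$, we obtain $\int_UQ_j(\lambda;r)\,d\lambda\lesssim r^{d_j+2\eps}$. Markov's inequality and the Borel--Cantelli lemma, along $r=2^{-i}$, show that $d_j(\lambda)\ge d_j(\lambda_0)+\eps$ for almost every $\lambda\in U$. So $\lambda_0$ is not a Lebesgue point of $d_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
Let $\lambda_0$ be an interior point of $\Lambda$ at which Lemma \ref{lem:ind} holds for all $j$. At this point, $d_j<1+d_{j-1}$ implies $d_{j+1}=d_j$.

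If $d_1<1$, this gives by induction $d_j=d_1$ for all $j\ge1$, contradicting $d_{j_0}>1$. Hence $d_1\ge1$. If $d_2\le1$, it gives in the same way $d_j=d_2$ for all $j\ge2$, which is again impossible. Hence $d_2>1$.

Put $\eta=(d_2-1)/2$ and $\eps=\eta/(a+1)$. Let $I$ be an interval centred at $\lambda_0$ such that Lemma \ref{lem:unif} holds on $3I$ for $j=1,2$. For $\rho^a\le t\le\rho$, Lemma \ref{lem:fact} gives
\[
Q(\lambda;t,\rho)\lesssim\log^C(2/\rho)\,\rho^{d_2-\eps}(t/\rho)^{1-\eps}\lesssim\log^C(2/\rho)\,t\,\rho^{2\eta-a\eps}\lesssim t\rho^\eta.
\]
For $t\ge\rho$, Lemma \ref{lem:doub} gives $Q(\lambda;t,\rho)\lesssim(t/\rho)Q_2(\lambda;\rho)\lesssim t\rho^\eta$.
\end{proof}

\section{Discarding the centres involved in tangencies}\label{s:tang}

As $\Lambda$ is arbitrary, countably many admissible intervals cover almost all of $(1/b,1)$. \textbf{From now on we fix an admissible interval $I$ and its exponent $\eta$.} For large $n$ we write
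\[
\delta=\delta_n,\qquad\sigma=\lambda_+^{n/(2a)},
\]
so that $\delta\le\sigma^{2a}\le\sigma^6$.

The series $P-P_n$ and its derivative are $O(n\lambda_+^n)=O(\sigma^a)$ on $\Lambda$. Hence, by \eqref{eq:adm} and Lemma \ref{lem:doub}, for each fixed $A\ge1$ and all $\lambda\in3I$,
\begin{equation}\label{eq:finite}
\PP\big(|P_n(\lambda)|\le At,\ |P_n'(\lambda)|\le A\rho\big)\lesssim t\rho^\eta\qquad\text{if }\rho\ge\sigma\text{ and }t\ge\min\{\rho,1\}^a.
\end{equation}
(For $\rho>1$ the bound is trivial.)

\begin{proposition}\label{prop:good}
There is $\gamma>0$ such that, for every large $n$, one has $e^{\gamma n}\le1/\sigma$ and there are sets $G(\lambda)\subset D^n$, depending measurably on $\lambda\in I$, with the following properties:
\begin{itemize}
\item[(1)] $\int_I\big(1-\delta\,\#G(\lambda)\big)\,d\lambda\le e^{-\gamma n}$;
\item[(2)] if $\omega\ne\omega'$ belong to $G(\lambda)$ and $|F_\omega(\lambda)-F_{\omega'}(\lambda)|\le\delta e^{\gamma n}$, then $|F'_\omega(\lambda)-F'_{\omega'}(\lambda)|>\sigma$.
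\end{itemize}
\end{proposition}

\subsection{Sparse families of polynomials}

Theorem \ref{thm:zahl} bounds multiplicities by $\Delta^{-\eps}$. The next lemma shows that, at scales well below $\Delta$, most of each curve has no neighbour at all. Let $\|p\|$ denote the largest absolute value of a coefficient of $p$.

\begin{lemma}\label{lem:sparse}
Fix $k\ge1$, $A\ge1$, $\eps>0$, and put $c_0=\frac1{2k(k+1)}$. Let $0<\delta'\le\Delta\le1$, and let $\cP$ be a set of polynomials of degree at most $k$ with $\|p\|\le A$. Assume that, for every $p\in\cP$,
\begin{itemize}
\item[(1)] $\|q-p\|>\Delta$ for all $q\in\cP\setminus\{p\}$;
\item[(2)] $\#\{q\in\cP:\|q-p\|\le r\}\le2r/\Delta$ for all $r\ge\Delta$.
\end{itemize}
Then
\[
\sum_{p\in\cP}\LL\big\{u\in[0,1]:\ |p(u)-q(u)|\le\delta'\text{ for some }q\in\cP\setminus\{p\}\big\}\lesssim\Delta^{-\eps}\Big(\frac{\delta'}\Delta\Big)^{c_0}\#\cP.
\]
\end{lemma}

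\begin{proof}
Let $N=\#\cP\ge1$; by (2), $N\le4A/\Delta$. Let $\Delta'=c\Delta$, where $c>0$ is a small constant depending on $k$ and $A$, and put
\[
m_p(u)=\#\{q\in\cP:|q(u)-p(u)|\le\Delta'/2\}.
\]

\emph{Step 1: a bound for the multiplicities.} Let $M=\lceil1/(N\Delta)\rceil\le2/\Delta$. Consider the union of $M$ shifted copies of $\cP$,
\[
\cP'=\Big\{p(u)+\frac iMu^{k+1}:\ p\in\cP,\ 0\le i<M\Big\}.
\]
This set is $\Delta/2$-separated. A ball of radius $r\ge\Delta$ meets at most $2rM+1$ copies, each of them in at most $\min\{N,4r/\Delta\}$ points. So it contains at most $2rMN+4r/\Delta\lesssim r/\Delta$ points of $\cP'$.

All norms on polynomials of degree at most $k+1$ are equivalent. Thus, if $c$ is small enough, $\cP'$ satisfies the hypothesis of Theorem \ref{thm:zahl} with degree $k+1$ at the scale $\Delta'$. The $M$ copies are images of one another under area-preserving shears, and $(\sum x_i)^{\frac{k+2}{k+1}}\ge\sum x_i^{\frac{k+2}{k+1}}$ for $x_i\ge0$. It follows that
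\[
\iint\Big(\sum_{p\in\cP}\mathbf 1_{p^{\Delta'}}\Big)^{1+\frac1{k+1}}\lesssim\frac{\Delta^{-\eps}}M\le\Delta^{1-\eps}N.
\]
At a point $(u,v)$ with $|v-p(u)|\le\Delta'/2$, the sum inside the integral is at least $m_p(u)$. Therefore
\begin{equation}\label{eq:mult}
\sum_{p\in\cP}\int_0^1m_p(u)^{\frac1{k+1}}\,du\lesssim\Delta^{-\eps}N.
\end{equation}

\emph{Step 2: enlarging the collisions.} By Lagrange interpolation, $\sup_{LV}|R|\le C_kL^k\sup_V|R|$ for every polynomial $R$ of degree at most $k$, every interval $V$ and every $L\ge1$. Define $L$ by $C_kL^k\delta'=\Delta'/2$. If $L<1$ then $\delta'\gtrsim\Delta$ and the lemma is trivial, so assume $L\ge1$.

Fix $p$. For $q\ne p$, the set $\{u\in[0,1]:|p(u)-q(u)|\le\delta'\}$ has at most $k+1$ components. Let $V$ be one of positive length, and put $V^*=LV\cap[0,1]$. Then $|p-q|\le\Delta'/2$ on $V^*$. By (1), and since $c$ is small, $V^*\ne[0,1]$. So one half of $LV$ lies in $[0,1]$, and $|V^*|\ge L|V|/2$. Summing over $q$ and $V$,
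\[
\sum_{(q,V)}\mathbf 1_{V^*}\le(k+1)\,m_p.
\]

Let $B_p=\{m_p>\sqrt L\}$, and let $B_p^*$ be the union of the intervals in which $B_p$ has density greater than $1/2$. By the Hardy--Littlewood maximal inequality, $\LL(B_p^*)\lesssim\LL(B_p)$. If $V\not\subset B_p^*$, then $V^*$ is not one of these intervals, so $|V|\le\frac4L\LL(V^*\setminus B_p)$. The components of this kind thus have total length at most
\[
\frac{4(k+1)}L\int_{[0,1]\setminus B_p}m_p\lesssim L^{-1/2}.
\]
The other components lie in $B_p^*$, and \eqref{eq:mult} gives $\sum_p\LL(B_p)\lesssim L^{-\frac1{2(k+1)}}\Delta^{-\eps}N$. Since $L\gtrsim(\Delta/\delta')^{1/k}$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}

Cover $I$ by $O(1/\sigma)$ disjoint intervals $J=[z,z+\sigma)$ with $z\in I$, and fix one of them. Choose an integer $k\ge j_0$, independent of $n$, such that $\sigma^k\le\delta$. For $\omega\in D^n$ put
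\[
p_\omega(u)=\sum_{i=0}^k\frac{F_\omega^{(i)}(z)}{i!}\sigma^iu^i.
\]
These polynomials have bounded coefficients. For large $n$,
\begin{equation}\label{eq:taylor}
|F_\omega(z+\sigma u)-p_\omega(u)|\le\delta\qquad(0\le u\le1).
\end{equation}
There is also a constant $A_1$ such that, if $|F'_\omega-F'_{\omega'}|\le\sigma$ at some point of $J$, then $|F'_\omega(z)-F'_{\omega'}(z)|\le A_1\sigma$.

\emph{Step 1: regular words.} For $r>0$, define
\[
N_r(\omega)=\#\big\{\omega'\in D^n\setminus\{\omega\}:\ |F'_\omega(z)-F'_{\omega'}(z)|\le2A_1\sigma,\ \|p_\omega-p_{\omega'}\|\le r\big\}.
\]
We claim that
\begin{equation}\label{eq:pairs}
\delta^2\sum_{\omega\in D^n}N_r(\omega)\lesssim r\sigma^\eta.
\end{equation}
For $r\ge\sigma^a$ this follows from \eqref{eq:finite}, since $\|p_\omega-p_{\omega'}\|\le r$ implies $|F_\omega(z)-F_{\omega'}(z)|\le r$. For $r\le\sigma^a$, note that the derivatives of $F_\omega-F_{\omega'}$ at $z$ of order less than $j_0$ are $O(r\sigma^{-j_0})$. By Lemma \ref{lem:order} and \eqref{eq:a}, the left-hand side of \eqref{eq:pairs} is
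\[
\lesssim(n^{j_0}r\sigma^{-j_0})^s\le n^{j_0s}\,r\,\sigma^{a(s-1)-j_0s}\le n^{j_0s}r\sigma^2\lesssim r\sigma^\eta.
\]

Put $\Delta=\delta\sigma^{-\eta/2}$. Call $\omega$ \emph{regular} if $N_{2^i\Delta}(\omega)<2^i$ for every $i\ge0$. By \eqref{eq:pairs}, the mean of $N_{2^i\Delta}$ over $D^n$ is $O(2^i\sigma^{\eta/2})$. The condition is automatic when $2^i\ge b^n$. By Markov's inequality, the proportion of irregular words is $O(n\sigma^{\eta/2})$.

\emph{Step 2: tangential collisions between regular words.} For $\lambda\in J$, let $G(\lambda)$ be the set of regular words $\omega$ for which no other regular word $\omega'$ satisfies
\begin{equation}\label{eq:coll}
|F_\omega(\lambda)-F_{\omega'}(\lambda)|\le\delta\sigma^{-\eta/4}\quad\text{and}\quad|F'_\omega(\lambda)-F'_{\omega'}(\lambda)|\le\sigma.
\end{equation}
For $l\in\mathbb Z$, let $\mathcal C_l$ be the class of regular words with $F'_\omega(z)\in[lA_1\sigma,(l+2)A_1\sigma)$. Each regular word lies in two classes, and two regular words satisfying \eqref{eq:coll} lie in a common class.

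By the definition of regularity, $\omega\mapsto p_\omega$ is injective on $\mathcal C_l$, and its image satisfies hypotheses (1) and (2) of Lemma \ref{lem:sparse}. By \eqref{eq:taylor}, the first inequality of \eqref{eq:coll} at $\lambda=z+\sigma u$ implies $|p_\omega(u)-p_{\omega'}(u)|\le\delta'$, where $\delta'=3\delta\sigma^{-\eta/4}\le\Delta$. Apply Lemma \ref{lem:sparse} to each class and sum over $l$. Since $\Delta\ge b^{-n}$, we get, for every $\eps>0$,
\[
\frac1\sigma\int_J\big(1-\delta\,\#G(\lambda)\big)\,d\lambda\lesssim n\sigma^{\eta/2}+b^{\eps n}\sigma^{c_0\eta/4}.
\]
For small $\eps$, the right-hand side decays exponentially in $n$. It remains to sum over $J$, and to choose $\gamma$ so small that (1) holds and $e^{\gamma n}\le\sigma^{-\eta/4}$. \qed

\section{Proof of Theorem \ref{thm:E}}\label{s:equi}

We study the increments
\[
H_{n,t}(\lambda)=\|\nu_{\lambda,n}*(\varphi_t-\varphi_{2t})\|_{L^1}\le2,\qquad n\in\N\cup\{\infty\}.
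\]
Call $\ell$ a \emph{dyadic length} if $\ell=2^{-i}|I|$ for some $i\ge0$. In that case $\EE_\ell$ denotes the conditional expectation with respect to the partition of $I$ into intervals of length $\ell$.

\subsection{The second moment}

\begin{lemma}\label{lem:trans}
Let $t\le\sigma^2$ and $\sigma\le\rho\lesssim1$. Then
\[
\EE\,\LL\big\{\lambda\in3I:\ |P_n(\lambda)|\le4t,\ \rho/2\le|P_n'(\lambda)|\le\rho\big\}\lesssim t\rho^\eta.
\]
\end{lemma}

\begin{proof}
Cut $3I$ into $O(1/\rho)$ intervals of length $O(\rho)$, on each of which $P_n'$ varies by at most $\rho/4$. If one of them meets the set, then $\rho/4\le|P_n'|\le2\rho$ on it, so the intersection has measure $O(t/\rho)$. At the left endpoint of this interval one then has $|P_n|\lesssim\rho^2$ and $|P_n'|\lesssim\rho$. By \eqref{eq:finite}, this has probability $O(\rho^{2+\eta})$. The total is $O(\rho^{-1}\cdot t\rho^{-1}\cdot\rho^{2+\eta})$.
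\end{proof}

\begin{proposition}\label{prop:L2}
Let $n$ be large and $\delta\le t\le\ell\le\delta e^{\gamma n/2}$, with $\ell$ a dyadic length. There is a function $Z\ge0$ on $I$ such that
\[
\EE_\ell H_{n,t}\le C\Big(\frac\delta t\Big)^{1/2}+Z,\qquad\int_IZ\,d\lambda\le C\Big(\frac t\ell\Big)^{\eta/4}.
\]
\end{proposition}

\begin{proof}
Put $\rho_0=(t/\ell)^{1/2}$. Note that $\ell\le\sigma^5$ and $\rho_0\ge e^{-\gamma n/4}\ge\sigma$.

For each interval $J$ of the partition, choose $\lambda_J\in J$ at which $\#G(\lambda)$ is largest. Write $G_J=G(\lambda_J)$ and $g_J=1-\delta\,\#G_J$. By Proposition \ref{prop:good},
\[
\sum_J\ell g_J\le e^{-\gamma n}.
\]
Let $\nu^J_\lambda$ be the measure with an atom of mass $\delta$ at $F_\omega(\lambda)$ for each $\omega\in G_J$, and let $\kappa=\varphi_t-\varphi_{2t}$. All the measures involved live in a fixed bounded interval. Hence
\begin{equation}\label{eq:goodbad}
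H_{n,t}(\lambda)\lesssim\|\nu^J_\lambda*\kappa\|_{L^2}+g_J,\qquad
\|\nu^J_\lambda*\kappa\|_{L^2}^2=\delta^2\sum_{\omega,\omega'\in G_J}\Phi\big(F_\omega(\lambda)-F_{\omega'}(\lambda)\big),
\end{equation}
where $\Phi=\kappa*\kappa$. The function $\Phi$ is continuous, supported in $[-4t,4t]$, bounded by $O(1/t)$, and has integral $0$. So it has a primitive $\Psi$ supported in $[-4t,4t]$ with $|\Psi|\lesssim1$.

Let $w_J$ be the continuous piecewise linear function which equals $1$ on $J$ and $0$ outside $3J$. Take $\omega\ne\omega'$ in $G_J$, and put
\[
R=F_\omega-F_{\omega'},\qquad V=\{\lambda\in3J:|R(\lambda)|\le4t\}.
\]
We estimate $\int w_J\,\Phi(R)\,d\lambda$, which vanishes if $V$ is empty. Otherwise $|R(\lambda_J)|\le4t+O(\ell)\le\delta e^{\gamma n}$, so $|R'(\lambda_J)|>\sigma$ by Proposition \ref{prop:good}. As $R'$ varies by $O(\ell)$ on $3J$, one has $|R'|\ge\sigma/2$ on $3J$.
\begin{itemize}
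\item If $|R'(\lambda_J)|\le2\rho_0$, then $|R'|\le3\rho_0$ on $3J$. We use the trivial bound $O(\LL(V)/t)$.
\item If $|R'(\lambda_J)|>2\rho_0$, then $|R'|\ge\rho_0$ on $3J$. An integration by parts gives
\[
\Big|\int w_J\,\Phi(R)\Big|=\Big|\int\Psi(R)\Big(\frac{w_J}{R'}\Big)'\Big|\lesssim\LL(V)\Big(\frac1{\ell\rho_0}+\frac1{\rho_0^2}\Big)\lesssim\frac{\rho_0}t\,\LL(V),
\]
because $\rho_0^2=t/\ell$ and $\ell\le\rho_0$.
\end{itemize}
In both cases
\[
\Big|\int w_J\,\Phi(R)\Big|\lesssim\frac1t\int_V\chi(|R'|)\,d\lambda,\qquad\text{where }\chi=\mathbf 1_{[\sigma/2,3\rho_0]}+\rho_0\mathbf 1_{[\sigma/2,+\infty)}.
\]

Let $X_J$ be $\delta^2$ times the sum of $|\int w_J\Phi(R)|$ over the pairs $\omega\ne\omega'$ in $G_J$. The intervals $3J$ have bounded overlap. We may now extend the sum to all pairs of words, and apply Lemma \ref{lem:trans} with $\rho=2^i\sigma$. This gives
\[
\sum_JX_J\lesssim\frac1t\,\EE\int_{3I}\mathbf 1_{\{|P_n|\le4t\}}\,\chi(|P_n'|)\,d\lambda\lesssim\sum_{\rho\lesssim\rho_0}\rho^\eta+\rho_0\sum_{\rho\lesssim1}\rho^\eta\lesssim\rho_0^\eta.
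\]

The pairs $\omega=\omega'$ contribute $O(\delta/t)$ to the sum in \eqref{eq:goodbad}, and $w_J\ge\mathbf 1_J$. Therefore
\[
\frac1\ell\int_J\|\nu^J_\lambda*\kappa\|_{L^2}^2\,d\lambda\lesssim\frac\delta t+\frac{X_J}\ell.
\]
By the Cauchy--Schwarz inequality, the first assertion holds with $Z=C\big((X_J/\ell)^{1/2}+g_J\big)$ on $J$. By the same inequality, $\int_IZ\lesssim\rho_0^{\eta/2}+e^{-\gamma n}\lesssim(t/\ell)^{\eta/4}$.
\end{proof}

\subsection{Summing the increments}

Below, $\gamma_1,\gamma_2,\gamma_3$ are positive constants and $\delta_\infty=0$.

\begin{proposition}\label{prop:mean}
For almost every $\lambda\in I$ the measure $\nu_\lambda$ has a density. For large $n$ and $\delta_n\le t\le\delta_ne^{\gamma n/4}$,
\begin{equation}\label{eq:mean}
\int_Ie_n(\lambda,t)\,d\lambda\lesssim\Big(\frac{\delta_n}t\Big)^{1/2}+e^{-\gamma_3n}.
\end{equation}
\end{proposition}

\begin{proof}
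Apply Proposition \ref{prop:L2} with $\ell$ comparable to $\delta_ne^{\gamma n/2}$. This gives
\begin{equation}\label{eq:near}
\int_IH_{n,t}\lesssim(\delta_n/t)^{1/2}+e^{-\gamma_1n}\qquad\text{for }\delta_n\le t\le\delta_ne^{\gamma n/4}.
\end{equation}
We first extend this to
\begin{equation}\label{eq:all}
\int_IH_{n,t}\lesssim(\delta_n/t)^{1/2}+t^{\gamma_2}\qquad\text{for }n\in\N\cup\{\infty\}\text{ and }\delta_n\le t\le1.
\end{equation}
We may assume that $t$ is small. Let $m$ be the largest integer with $t\le\delta_me^{\gamma m/4}$. Then $m$ is comparable to $\log(1/t)$, and $t\ge\delta_me^{\gamma m/4}/b\ge\delta_m$. If $m>n$, then \eqref{eq:near} applies directly, and $t\ge b^{-n}$ gives \eqref{eq:all}. If $m\le n$, then $\nu_{\lambda,n}$ is the convolution of $\nu_{\lambda,m}$ with a probability measure. So $H_{n,t}\le H_{m,t}$, and \eqref{eq:near} at level $m$ gives \eqref{eq:all}.

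Take $n=\infty$ in \eqref{eq:all} and sum over $t=2^{-i}\tau$. For almost every $\lambda\in I$, the sequence $\nu_\lambda*\varphi_{2^{-i}\tau}$ converges in $L^1$. Hence $\nu_\lambda$ has a density $f_\lambda$, and
\[
\int_I\|\nu_\lambda*\varphi_\tau-f_\lambda\|_{L^1}\,d\lambda\lesssim\tau^{\gamma_2}\qquad(0<\tau\le1).
\]

Now let $t$ be as in the statement. Then $t\le\lambda_+^{n/2}$, so there is $i\ge0$ with $\tau=2^it\in[\lambda_+^{n/2},2\lambda_+^{n/2})$. Summing \eqref{eq:all} over the scales $t,2t,\dots,\tau/2$ gives
\[
\int_I\|\nu_{\lambda,n}*(\varphi_t-\varphi_\tau)\|_{L^1}\,d\lambda\lesssim(\delta_n/t)^{1/2}+\tau^{\gamma_2}.
\]
Finally, translating $\varphi_\tau$ by $y$ changes it by at most $|y|/\tau$ in $L^1$. Hence $\|(\nu_{\lambda,n}-\nu_\lambda)*\varphi_\tau\|_{L^1}\lesssim\lambda_+^n/\tau\le\lambda_+^{n/2}$. These three estimates prove \eqref{eq:mean}.
\end{proof}

For $t=n^3\delta_n$ the right-hand side of \eqref{eq:mean} is summable in $n$. This proves part (1) of Theorem \ref{thm:E}.

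\subsection{Averaging over the levels}

We now prove part (2). Fix $M\in\{1,2,4,\dots\}$. For large $n$, put $T_n=2^{\lceil\sqrt n\rceil}\delta_n$, and let $\ell_n$ be the dyadic length in $[8^{\sqrt n}\delta_n,\,2\cdot8^{\sqrt n}\delta_n)$. By \eqref{eq:mean}, $e_n(\lambda,T_n)\to0$ almost everywhere. So it is enough to bound the Ces\`aro means of
\[
Y_n(\lambda)=\|\nu_{\lambda,n}*(\varphi_{M\delta_n}-\varphi_{T_n})\|_{L^1}.
\]

Sum Proposition \ref{prop:L2} over the scales $t=M\delta_n,2M\delta_n,\dots,T_n/2$, with $\ell=\ell_n$. This gives
\[
\EE_{\ell_n}Y_n\le CM^{-1/2}+Z_n,\qquad\int_IZ_n\lesssim(T_n/\ell_n)^{\eta/4}\lesssim2^{-\eta\sqrt n/2},
\]
with $C$ independent of $M$. In particular $Z_n\to0$ almost everywhere.

It remains to show that the Ces\`aro means of $\xi_n=Y_n-\EE_{\ell_n}Y_n$ tend to $0$ almost everywhere. One has $|\xi_n|\le2$. Moreover $Y_n$ is $O(1/\delta_n)$-Lipschitz, because the atoms of $\nu_{\lambda,n}$ move at bounded speed.

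Let $n'\ge n+4\sqrt{n'}$. Then $\ell_{n'}\le2^{1-\sqrt{n'}}\delta_n\le\ell_n$. So on each interval of the partition of mesh $\ell_{n'}$, the function $\xi_{n'}$ has mean zero, while $\xi_n$ varies by $O(2^{-\sqrt{n'}})$. Hence $|\int_I\xi_n\xi_{n'}|\lesssim2^{-\sqrt{n'}}$, and therefore
\[
\int_I\Big(\frac1N\sum_{n\le N}\xi_n\Big)^2d\lambda\lesssim N^{-1/2}.
\]
This is summable along $N=j^4$, so the means tend to $0$ almost everywhere along that sequence. Since the $\xi_n$ are bounded and $(j+1)^4/j^4\to1$, they tend to $0$ along all integers. Theorem \ref{thm:E} is proved. \qed

\section{Proof of Theorems \ref{thm:K} and \ref{thm:J}}\label{s:limsup}

Let $\Omega$ be the set of $\lambda$ for which the conclusions of Theorem \ref{thm:E} hold. For $\lambda\in\Omega$, the measure $\nu_\lambda$ has a density and is carried by $K_\lambda$, so $\LL(K_\lambda)>0$.

\subsection{The full measure statement}

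\begin{lemma}\label{lem:ubiq}
Let $\lambda\in\Omega$. Let $(r_n)$ be either $(n^3b^{-n})$, or $(Mb^{-n})$ for some $M\ge1$. Given an approximation function $\psi$, put
\[
h(n)=\min\{1,\psi(n)/r_n\},\qquad\cG=\{n:e_n(\lambda,r_n)\le1/2\}.
\]
If $\sum_{n\in\cG}h(n+m)=+\infty$ for infinitely many $m$, then \eqref{eq:full} holds.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\lambda$ and $(r_n)$, but not on $m$.

Let $n\in\cG$. The function $\nu_{\lambda,n}*\varphi_{r_n}$ vanishes outside $A_n(\lambda)+[-r_n,r_n]$, so this set has $\nu_\lambda$-measure at least $1/2$. By absolute continuity, its Lebesgue measure is $\gtrsim1$. Hence a maximal $r_n$-separated subset $S_n$ of $A_n(\lambda)$ satisfies $1/r_n\lesssim\#S_n\lesssim1/r_n$.

Fix $m\ge1$ as in the statement. For $n\in\cG$, put
\[
\tilde h(n)=b^{-m}h(n+m)\le\tfrac12,\qquad E_n=S_n+[0,\tilde h(n)r_n].
\]
Then $\LL(E_n)$ is comparable to $\tilde h(n)$. For $n<n'$ in $\cG$, each interval of $E_n$ meets at most $\tilde h(n)r_n/r_{n'}+2$ intervals of $E_{n'}$. Therefore
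\[
\LL(E_n\cap E_{n'})\lesssim\tilde h(n)\tilde h(n')+\frac{r_{n'}}{r_n}\tilde h(n').
\]
Now $\sum_{n<n'}r_{n'}/r_n\lesssim1$ and $\sum_{n\in\cG}\tilde h(n)=+\infty$. By the Chung--Erd\H os inequality, the set $E=\limsup_{n\in\cG}E_n\subset K_\lambda$ satisfies $\LL(E)\ge c$, where $c>0$ does not depend on $m$.

For $\omega\in D^m$, the map $y\mapsto F_\omega(\lambda)+\lambda^my$ sends $A_n(\lambda)$ into $A_{n+m}(\lambda)$. Moreover $\tilde h(n)r_n\le h(n+m)r_{n+m}\le\psi(n+m)$. So this map sends $E$ into $W^+_\lambda(\psi)$. The images of $K_\lambda$ under these maps cover $K_\lambda$. Thus, for every $y\in K_\lambda$,
\[
\LL\big(W^+_\lambda(\psi)\cap B(y,\lambda^m\operatorname{diam}K_\lambda)\big)\ge c\lambda^m.
\]
This holds for infinitely many $m$. Hence no point of $K_\lambda\setminus W^+_\lambda(\psi)$ is a density point of that set, which is therefore null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
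Let $\lambda\in\Omega$ and assume condition (1). Take $r_n=Mb^{-n}$, with $M$ a power of $2$. By Theorem \ref{thm:E}(2), the complement of $\cG$ has upper density at most $2C(\lambda)M^{-1/2}$. So $\cG$ has positive lower density if $M$ is large. For each $m$, the sequence $n\mapsto h(n+m)$ is non-increasing and has a divergent sum. By summation by parts, its sum over $\cG$ also diverges, and Lemma \ref{lem:ubiq} applies.

Assume instead condition (2), and take $r_n=n^3b^{-n}$. Then $\sum h(n)=+\infty$, and $\cG$ contains all large integers by Theorem \ref{thm:E}(1). Again Lemma \ref{lem:ubiq} applies.

Finally, fix $\psi$ with $\sum b^n\psi(n)=+\infty$, and an admissible interval $I$. Take $r_n=Mb^{-n}$, so that $\sum h(n)=+\infty$, and write $\cG(\lambda)$ for $\cG$. By \eqref{eq:mean} and Markov's inequality,
\[
\limsup_{n\to+\infty}\LL\{\lambda\in I:n\notin\cG(\lambda)\}\le CM^{-1/2},
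\]
with $C$ independent of $M$. Let $B_m$ be the set of $\lambda\in I\cap\Omega$ such that $\sum_{n\in\cG(\lambda)}h(n+m)<+\infty$. On $B_m$,
\[
\frac{\sum_{n\le N}h(n+m)\mathbf 1_{\{n\notin\cG(\lambda)\}}}{\sum_{n\le N}h(n+m)}\xrightarrow[N\to+\infty]{}1.
\]
Fatou's lemma gives $\LL(B_m)\le CM^{-1/2}$ for every $m$, and hence $\LL(\liminf_mB_m)\le CM^{-1/2}$. Lemma \ref{lem:ubiq} applies to every $\lambda\in I\cap\Omega$ outside $\liminf_mB_m$. Letting $M\to+\infty$ concludes the proof.
\end{proof}

\subsection{Applying the mass transference principle}

\begin{proof}[Proof of Theorem \ref{thm:J}]
Part (1) follows by covering $W_\lambda(\psi)$ with the intervals which define it, since $f(2r)\le2f(r)$.

For part (2), let $\lambda\in\Omega$. Any ball of radius $r\le1$ centred on $K_\lambda$ contains a copy of $K_\lambda$ scaled by a factor comparable to $r$, and this copy lies in $K_\lambda$. Since $\LL(K_\lambda)>0$, the set $K_\lambda$ satisfies the hypothesis of Theorem \ref{thm:mtp}. The centres $F_\omega(\lambda)$ belong to $K_\lambda$, and the levels with $\psi(n)=0$ can be ignored. So $\mathcal H^f(W_\lambda(\psi))=+\infty$ whenever $W_\lambda(f\circ\psi)$ has full measure in $K_\lambda$. It remains to apply Theorem \ref{thm:K} to $f\circ\psi$.

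For part (3), the upper bound follows from part (1). Let $0<\alpha<\alpha'<\min\{1,s_\psi\}$, and suppose that $\sum n^{-3}b^n\psi(n)^\alpha$ converges. Then $\psi$ decays exponentially, so $n^3\psi(n)^{\alpha'-\alpha}$ is bounded. It follows that $\sum b^n\psi(n)^{\alpha'}$ converges, which contradicts $\alpha'<s_\psi$. Thus $\psi^\alpha$ satisfies condition (2) of Theorem \ref{thm:K}. By part (2), $\mathcal H^\alpha(W_\lambda(\psi))=+\infty$ for every $\lambda\in\Omega$.
\end{proof}

\section{Some perspectives}\label{sec:persp}

\subsection{What remains of Baker's conjecture}

Theorem \ref{thm:K} does not give a single null set of parameters which works for every irregular $\psi$. The typical case left open is $\psi(n)=b^{-n}$ on a sparse set of levels chosen according to $\lambda$, and $\psi(n)=0$ elsewhere. By Lemma \ref{lem:ubiq}, the full conjecture would follow if, for almost every $\lambda$, there were $M$ such that $e_n(\lambda,Mb^{-n})\le1/2$ for \emph{all} large $n$. We obtain this for a set of levels whose lower density tends to $1$ as $M$ grows, and for all large levels when $M$ is replaced by $n^3$. Removing the exceptional levels seems to require a variance estimate for the number of collisions, as does the Poisson behaviour suggested in \cite{BS}. We have not proved such an estimate.

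\subsection{Other families}

The argument rests on two features of the sums $F_\omega$: their convolution structure, and the bound on the order of vanishing given by Lemma \ref{lem:order}. A bound of this kind holds for many analytic families of iterated function systems. It would be interesting to extend Theorem \ref{thm:K} to such families, in particular to those with unequal contraction ratios, for which the convolution structure is lost.

\end{document}
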